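\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand{\Q}{\mathbf{Q}}\newcommand{\Z}{\mathbf{Z}}\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}\newcommand{\F}{\mathbf{F}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}\newcommand{\bz}{\mathbf{z}}\newcommand{\bH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}\newcommand{\hh}{\hat h}\newcommand{\cM}{\mathcal{M}}
\newcommand{\an}{\mathrm{an}}\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Lrk}{L\text{-}\!\operatorname{rk}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Tam}{Tam}
\DeclareMathOperator{\Reg}{Reg}\DeclareMathOperator{\Char}{char}\DeclareMathOperator{\Det}{Det}
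\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Strong BSD in a family of abelian surfaces]{Strong BSD for almost all members of a family of absolutely simple abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $J$ be the Jacobian of $X_0(35)/w_7$, an absolutely simple abelian surface over $\Q$. We prove the strong Birch--Swinnerton-Dyer Conjecture for $100\%$ of the quadratic twists $J^d$ with $d$ in $18$ residue classes modulo $35$. These make up $35/64$ of all quadratic twists of $J$, and half of them have Mordell--Weil rank $2$. More generally, we give conditions under which a single verification of the $2$-part of the conjecture implies the whole conjecture throughout a family of twists of a modular abelian variety. At odd primes we use known cases of Kato's main conjecture.
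\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $A/\Q$ be an abelian variety whose $L$-function continues to $s=1$, with leading Taylor coefficient $L^*(A,1)$ there. Put
\[ \#\Sha(A)_\an=\frac{L^*(A,1)\cdot\#A(\Q)_\tors\cdot\#A^\vee(\Q)_\tors}{\Omega_A\cdot\Reg_A\cdot\Tam(A)}. \]
\emph{Strong BSD} asserts that $L(A,s)$ vanishes to order $\operatorname{rk}A(\Q)$ at $s=1$, and that $\Sha(A)$ is finite of order $\#\Sha(A)_\an$.

Suppose that $A$ is attached to a newform $f\in S_2(\Gamma_0(N))$, and write $\Lrk A$ for the order of vanishing of $L(f,s)$ at $s=1$. If $\Lrk A\le1$, then by Gross--Zagier \cite{GZ} and Kolyvagin--Logach\"ev \cite{KL} the statement about the rank is true, $\Sha(A)$ is finite, and $\#\Sha(A)_\an$ is a positive rational number. Strong BSD then says that
\[ \delta_p(A)=v_p\bigl(\#\Sha(A)_\an/\#\Sha(A)\bigr) \]
vanishes for all primes $p$. The integer $\delta_p(A)$ is an isogeny invariant \cite[I.7]{Mi}.

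\subsection{Strong BSD for elliptic curves}
Burungale, Skinner, Tian and Wan \cite{BSTW} found the first infinite families of non-CM elliptic curves satisfying strong BSD. Recently OpenAI \cite{OAI} announced strong BSD for all elliptic curves over $\Q$ of Selmer corank at most one. Together with Smith's work on Selmer groups, this covers almost all quadratic twists of any given curve. See also \cite{BT}.

\subsection{Strong BSD in higher dimension}
The conjecture for an absolutely simple variety of dimension at least $2$ does not reduce to elliptic curves. Keller and Stoll \cite{KS} obtained the first examples, namely $96$ isogeny classes of modular abelian surfaces. They treat one surface at a time, by computing a Heegner index and performing descents at the remaining primes, which always include $2$. In a family, the order of $\Sha$ grows, every prime occurs as a prime of additive reduction, and the rank is not known in advance.

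\subsection{New results in this paper}
Let $J$ be the Jacobian of the curve
\begin{equation}\label{curve}
 X_0(35)/w_7\colon\quad y^2=(t+1)(t^2+4)(t^3-5t^2+3t-19).
\end{equation}
It is absolutely simple, with real multiplication by $\Q(\sqrt{17})$. Let $\mathcal D$ be the set of squarefree integers $d$ prime to $35$ such that $(\frac d5)=-1$ or $(\frac d7)=1$. It has density $35/64$ among the squarefree integers, ordered by absolute value.

\begin{theorem}\label{main}
Strong BSD holds for $J^d$ for all $d\in\mathcal D$ outside a set of density zero. More precisely:
\begin{enumerate}
\item It holds for every $d\in\mathcal D$ with $\Lrk J^d\le1$.
\item The $d\in\mathcal D$ with $\Lrk J^d=0$, and those with $\Lrk J^d=1$, each have density $1/2$ in $\mathcal D$. In the second case $J^d(\Q)$ has rank $2$.
\end{enumerate}
\end{theorem}

Part (1) comes from a result valid in any dimension. Consider two conditions on a modular abelian variety $A$ of level $N$ with newform $f=\sum a_nq^n$.
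\begin{itemize}
\item[(M)] Every composition factor of $A[2]$ is a quotient of the permutation module $\F_2[\Hom(k,\overline\Q)]$ of some number field $k$ for which the class groups of the fields $k(\mu_{2^n})$ have bounded $2$-rank.
\item[(R)] For all $\p\nmid2$, the module $A[\p]$ is irreducible, and it is ramified at every prime $q\mid N$ with $q\notin\p$.
\end{itemize}
Iwasawa's conjecture $\mu=0$ predicts that (M) always holds.

\begin{theorem}\label{general}
Assume that $N$ is odd and that $A$ satisfies {\upshape(M)}. Let $d$ and $d_0$ be squarefree integers of the same sign with $\Lrk A^d\le1$ and $\Lrk A^{d_0}\le1$.
\begin{enumerate}
\item We have $\delta_2(A^d)\ge0$. If $\delta_2(A^{d_0})=0$, then $\delta_2(A^d)=0$.
\item Assume also that $N$ is squarefree and not prime, that {\upshape(R)} holds, that $(d,N)=1$, and that $a_q(\frac dq)=-1$ for some prime $q\mid N$. If $3\mid d$, assume that $a_3^2-1$ is prime to $3$. Then $\delta_2(A^{d_0})=0$ implies strong BSD for $A^d$.
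\end{enumerate}
\end{theorem}

The link with Iwasawa theory is Theorem~\ref{descent}, which expresses $\delta_p$ through the defect in Kato's main conjecture for every $p$ and every reduction type. In $L$-rank $1$ it requires an exact form of Perrin-Riou's conjecture \cite{PR93} on Kato's class (compare \cite{BKS}). The known cases \cite{BDV,BSTW} assume $p$ odd and $p^2\nmid N$, which excludes $2$ and the divisors of $d$. We prove the formula without these assumptions by differentiating in a direction that is unramified at $p$.

At odd primes we quote the main conjecture from \cite{SU,Sk} and from the preprints \cite{FW,BSTW}; see Theorem~\ref{imc}. This is the only place where the latter two are used. It is also the only reason for restricting to $\mathcal D$, and we do not prove strong BSD for the other residue classes.

\subsection{Structure of the paper}
Section~\ref{s:kato} recalls Kato's classes and defines the defect. Section~\ref{s:pr} computes Kato's class when $L(f,1)=0$, and Section~\ref{s:descent} deduces the formula for $\delta_p$. In Section~\ref{s:twists} we follow the defect through a family of twists and prove Theorem~\ref{general}. Section~\ref{s:example} treats $J$.

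\subsection{Terms and notation}
A \emph{modular abelian variety} $A$ is attached to a newform $f\in S_2(\Gamma_0(N))$, and we require that $\operatorname{End}_{\overline\Q}(A)=\operatorname{End}_\Q(A)$ is the maximal order $\cO$ of $F=\Q(f)$. We put $B=A^\vee$, $T=T_pA$, $V=T\otimes\Q$, $\cO_p=\cO\otimes\Z_p$, $F_p=F\otimes\Q_p$ and $F_\R=F\otimes\R$. A subscript $\p$ denotes the component at a prime $\p\mid p$ of $F$. We read $L(f,s)$ as the tuple $(L(f^\sigma,s))_\sigma$. Superscripts $\pm$ denote eigenspaces of complex conjugation.

A linear form on an $F$-module, or a pairing for which $F$ is self-adjoint, is the trace of a unique $F$-linear one. Unless we call them \emph{ordinary}, we use these $F$-linear versions of the Weil pairing $\langle\,,\rangle$, the N\'eron--Tate pairing $\hh$, intersection numbers, periods and logarithms. An undetermined sign $\pm$ in a formula depends only on conventions.

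\section{Kato's classes and the defect}\label{s:kato}

In this section we define an element $u_\p(A)$ that is a unit exactly when the main conjecture holds. We then write it as a determinant, in a way that also works for $p=2$.

\subsection{Results of Kato}
Let $S$ be a finite set of primes containing the divisors of $Np$. Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S\cup\{\infty\}$. Put $E=\prod_{q\in S}L_q(f,1)^{-1}\in F^\times$.

\begin{theorem}[Kato]\label{kato1}
There is a variety $A$ in each isogeny class, which we call \emph{adapted}, with the following property. Fix $\gamma\in H^1(B(\CC),\Z)$ and an integer $\kappa>1$ prime to $6$ with $\kappa\equiv1\bmod N$. For $S$ prime to $\kappa$, and $m$ with all prime factors in $S$, there are classes $z_{m,S}\in H^1(\Z[\mu_m,1/S],T)$ such that:
\begin{enumerate}
\item If $m\mid m'$ and $S\subseteq S'$, the corestriction of $z_{m',S'}$ is
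\[ \prod_{\ell\in S'\setminus S}(1-a_\ell\ell^{-1}\sigma_\ell^{-1}+\ell^{-1}\sigma_\ell^{-2})\,z_{m,S}. \]
\item We have $\exp^*z_{m,S}\in H^0(B,\Omega^1)\otimes\Q(\mu_m)$. For a character $\psi$ modulo $m$ and $C\in H_1(B(\CC),\Q)^{\psi(-1)}$,
\[ \sum_b\psi(b)\int_C\sigma_b\exp^*z_{m,S}=(\kappa^2-\kappa\bar\psi(\kappa))^2L_S(f,\psi,1)\,\gamma(C). \]
\end{enumerate}
\end{theorem}
\begin{proof}
Choose $A$ so that $H^1(B(\CC),\Z)$ is the $\cO$-lattice generated by the image of $H^1(Y_1(N)(\CC),\Z)$. It is spanned by the elements $\delta(f,1,\xi)$ with $\xi\in\mathrm{SL}_2(\Z)$ \cite[Theorem 13.6]{Ka}. Take the corresponding combination of the classes \cite[(8.1.3)]{Ka} with $c=d=\kappa$, and apply \cite[Proposition 8.12, Theorems 6.6 and 9.7]{Ka}.
\end{proof}

For any other member of the isogeny class, the same holds with bounded denominators. Let $\Gamma$ be the Galois group of the cyclotomic $\Z_p$-extension of $\Q$. Put $\Lambda=\cO_p[[\Gamma]]$ and $\bH^i=H^i(G_S,T\otimes\Lambda)$. The classes $z_{p^n,S}$ give an element of $\bH^1$, and we let $\bz$ be its quotient by $(\kappa^2-\kappa\sigma_\kappa)^2$. Let $z\in H^1(G_S,V)$ be the value of $\bz$ at the trivial character.

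We assume that $\gamma$ is nonzero on $H_1(B(\CC),\Q)^+$. For $0\ne\omega\in H^0(B,\Omega^1)$, define $\Omega\in F_\R^\times$ by $\int_C\omega=\Omega\gamma(C)$ on this space. Then
\begin{equation}\label{rank0}
 \exp^*z=E\,\frac{L(f,1)}{\Omega}\,\omega .
\end{equation}

\begin{theorem}[Kato]\label{kato2}
The module $\bH^2$ is torsion, and $\bH^1[1/p]$ is free of rank one over $\Lambda[1/p]$. The element $\bz$ lies in $\bH^1[1/p]$, has nonzero components, and is determined by its dual exponentials. If $A$ has potentially good reduction at $p$, then $\Char\bH^2_\p$ divides $\Char(\bH^1_\p/\Lambda_\p\bz)$ in $\Lambda_\p[1/p]$.
\end{theorem}
\begin{proof}
See \cite[Theorems 12.4 and 12.5]{Ka}, where $p=2$ is allowed. Kato removes only the Euler factor at $p$. Removing another one multiplies both characteristic ideals by the same factor; compare \cite[Proposition 2.4]{GV}.
\end{proof}

\begin{definition}
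Choose $\gamma$ so that it restricts to a basis of the $\cO_p$-module $\Hom(H_1(B(\CC),\Z)^+,\Z_p)$. The \emph{defect} is
\[ u_\p(A)=\Char(\bH^1_\p/\Lambda_\p\bz)\big/\Char\bH^2_\p\in\operatorname{Frac}(\Lambda_\p)^\times/\Lambda_\p^\times . \]
Here, and for indices below, denominators of $\bz$ and $z$ are cleared in the usual way. The defect does not depend on $S$. Kato's main conjecture, on the branch through the central point, says that it is a unit.
\end{definition}

\subsection{The defect as a determinant}
Let $R$ be a complete local noetherian ring with finite residue field of characteristic $p$. Let $M$ be a free $R$-module of rank $2$ with a continuous action of $G_S$. Denote by $H^i_+(M)$ the cohomology of the mapping fibre of $R\Gamma(G_S,M)\to R\Gamma(\R,M)$.

This complex is perfect and commutes with base change, because cohomology with compact support and the local cohomology at finite primes do \cite[\S1.6]{FK}. Over the residue field, $H^i(G_S,M)\to H^i(\R,M)$ is injective for $i=0$, surjective for $i=2$ and bijective for $i\ge3$ \cite[I.4.10, I.4.16]{Mi}. By Tate's Euler characteristic formula, the complex is therefore represented by a map
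\[ \varphi\colon R^{a+2}\longrightarrow R^a \]
in degrees $1$ and $2$. If $M^{G_S}=0$, there is an exact sequence
\begin{multline}\label{plus}
0\to M^+\to H^1_+(M)\to H^1(G_S,M)\to H^1(\R,M)\\
\to H^2_+(M)\to H^2(G_S,M)\to H^2(\R,M)\to0 .
\end{multline}
For $x_1,x_2\in\ker\varphi$, put
\[ \Det(x_1,x_2)=\frac{\det(x_1,x_2,y_1,\dots,y_a)}{\det(\varphi y_1,\dots,\varphi y_a)}. \]
This is defined over any localization of $R$ over which $\varphi$ is onto, and it is independent of the $y_i$. Over a discrete valuation ring, its valuation is the length of $\ker\varphi/\langle x_1,x_2\rangle$ minus the length of $\operatorname{coker}\varphi$.

\begin{lemma}\label{det}
Let $e$ be a basis of $T_\p^+$, and let $\tilde\bz\in H^1_+(T_\p\otimes\Lambda_\p)[1/p]$ lift $\bz_\p$.
\begin{enumerate}
\item We have $u_\p(A)=\Det(e,\tilde\bz)$.
\item Suppose that $H^2(G_S,V_\p)=0$. Then $u_\p(A)$ has a finite value $u_\p(0)$ at the trivial character, which is nonzero if and only if $z_\p\ne0$. In that case $\Nm u_\p(0)$ has the same $p$-adic valuation as
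\[ [H^1(G_S,T_\p):\cO_\p z_\p]\big/\#H^2(G_S,T_\p). \]
\end{enumerate}
\end{lemma}
\begin{proof}
Both $T_\p^+$ and $T_\p^-$ have rank one, so $H^1(\R,T_\p)$ and $H^2(\R,T_\p)$ have the same length. These terms therefore cancel in \eqref{plus}, for $M=T_\p\otimes\Lambda_\p$ as well as for $M=T_\p$. Localizing at the primes of height one gives (1). In (2), the $y_i$ can be chosen so that the denominator of $\Det$ is nonzero at the trivial character. So $u_\p(0)$ is the corresponding determinant for $M=T_\p$.
\end{proof}

\section{Computing Kato's class when $L(f,1)=0$}\label{s:pr}

Throughout this section $L(f,1)=0$, and $p$ is arbitrary. By \eqref{rank0}, $z$ lies in the Bloch--Kato Selmer group $H^1_f(\Q,V)$. We relate $z$ to the derivative of a Mazur--Tate element \cite{MT} of auxiliary prime conductor $\ell$, in the manner of Rubin \cite{Ru}. We then prove a Gross--Zagier formula for this derivative. The treatment of the places above $\ell$ adapts an idea from \cite{PR87}, and the count of matrices is an elementary form of the split side of Jacquet's trace formula \cite{Ja}.

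All statements are invariant under isogeny. So we take $B\subseteq J_0(N)$, and we identify $V$, $A(\Q)\otimes\Q$ and $B(\Q)\otimes\Q$ with $f$-parts for $J_0(N)$. Put $X=X_0(N)$ and $\omega=\sum_\sigma2\pi if^\sigma(z)\,dz$. Let $\{r\}$ be the geodesic from $r\in\Q$ to $i\infty$. We extend $\gamma$ to $H_1(X(\CC),\mathrm{cusps};\Z)$ by projecting to the plus part of the $f$-part. Its values have bounded denominators, and $\gamma(\{0\})=0$. We fix a basis $(\zeta_{p^n})$ of $\Z_p(1)$.

\subsection{A height pairing attached to a Galois element}
Let $G''$ be the absolute Galois group of the maximal abelian extension of $\Q^{\mathrm{ab}}$. Call $\tau\in G''$ \emph{regular} if $\tau-1$ is invertible on $V$. If $a_\tau\in F_p$ denotes the trace of $\tau$, this means that $a_\tau-2\in F_p^\times$.

Let $x,y$ be cocycles representing classes in $H^1_f(\Q,V)$. All local invariants of $x\cup y$ vanish, so there is a cochain $s\colon G_S\to F_p(1)$ with $ds=-x\cup y$. For regular $\tau$, put
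\[ h_\tau(x,y)=s(\tau)-\langle x(\tau),\tau(\tau-1)^{-1}y(\tau)\rangle\in F_p . \]
To interpret this, let $\mathcal E_x=F_p(1)\oplus V$ with $\sigma(a,v)=(\sigma a+\langle x(\sigma),\sigma v\rangle,\sigma v)$. Then $(s,y)$ is a cocycle in $\mathcal E_x$ lifting $y$, and $h_\tau(x,y)$ is the class of its value at $\tau$ in $\mathcal E_x/(\tau-1)\mathcal E_x\simeq F_p(1)$. Cocycles with values in $F_p(1)$ vanish on $G''$. So $h_\tau$ is a well-defined $F_p$-bilinear form on classes. The same definition works for Selmer classes over a quadratic field.

\begin{lemma}\label{nonzero}
If $0\ne x\in H^1_f(\Q,V_\p)$, then $h_\tau(x,x)\ne0$ for some regular $\tau$.
\end{lemma}
\begin{proof}
By \cite{Ri76}, the image of $G_\Q$ on $V$ is open in the group of elements of $\mathrm{GL}_2(F_p)$ with determinant in $\Q_p^\times$. So the image of $G''$ is open in $\mathrm{SL}_2(F_p)$, and a regular $\tau$ exists.

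The image of $G_\Q$ contains nontrivial scalars, so $x$ restricts to a nonzero equivariant homomorphism on $G_{\Q(V)}$. Since $V^{G_\Q}=0$, it stays nonzero on $G_{\Q^{\mathrm{ab}}(V)}$, and its values there span $V_\p$. Choose $\sigma,\sigma'$ in this group with $\langle x(\sigma),x(\sigma')\rangle\ne0$. Their commutator $\nu\in G''$ acts trivially on $V$, and it satisfies $x(\nu)=0$ and $s(\nu)=2\langle x(\sigma),x(\sigma')\rangle$. Hence $h_{\tau\nu}(x,x)-h_\tau(x,x)=s(\nu)\ne0$.
\end{proof}

Fix a regular $\tau$. Exhaust $\overline\Q$ by finite Galois extensions, the $n$th of which contains $\mu_{2p^n}$ and the $p^n$th roots of $1,\dots,n$. Choose a prime $\ell=\ell_n$ unramified in the $n$th field, and a place above it with a Frobenius element $\tau_n$ that agrees with $\tau$ on that field. Define
\[ \lambda\colon(\Z/\ell)^\times\to\Z/p^n,\qquad u^{(\ell-1)/p^n}\equiv\zeta_{p^n}^{\lambda(u)} \]
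modulo this place. Then $\lambda(-1)=0$ and $\sum_u\lambda(u)=0$.

From now on $n$ is large. Then $\lambda$ vanishes on any given finite set of primes, and $\ell$ splits completely in any given number field fixed by $G''$. Put
\[ \Theta_n=\sum_{u\in(\Z/\ell)^\times}\lambda(u)\{u/\ell\}\in H_1(X(\CC),\Z/p^n). \]
Limits are $p$-adic limits of arbitrary lifts as $n\to\infty$. For example, $a_\ell\to a_\tau$.

\subsection{Comparing $\Theta_n$ with Kato's class}

\begin{proposition}\label{rubin}
For $y\in H^1_f(\Q,V)$, we have
\[ E\,\gamma(\Theta_n)\log_\omega(y)\longrightarrow\pm(a_\tau-2)\,h_\tau(z,y). \]
\end{proposition}
\begin{proof}
Both sides are $F_p$-linear in $y$, so it suffices to prove this for the ordinary pairings. Put $k=(\kappa^2-\kappa)^2$. After multiplying $\gamma$ and $y$ by fixed integers, all classes and cochains below are integral, $y$ is trivial at the places in $S\cup\{\infty\}$ other than $p$, and $y(\tau_n)=(\tau_n-1)\upsilon_n$ with $\upsilon_n\in T$.

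View $\lambda$ as a character of $G_\Q$, and let $L$ be the cyclic field it cuts out. Let $z_L$ be the corestriction of $z_{\ell,S\cup\{\ell\}}$ to $L$, and let $\xi$ be the trace of $e^{2\pi i/\ell}$ to $L$. Then
\begin{equation}\label{expL}
 \exp^*z_L=-kE\ell^{-1}\sum_u\gamma(\{u/\ell\})\,\sigma_u(\xi)\,\omega .
\end{equation}
Indeed, a nontrivial character $\psi$ of $\Gal(L/\Q)$ is even, and it is trivial on $\kappa$ and on $S$. The $\psi$-components agree by Theorem~\ref{kato1}(2) and Birch's formula
\[ \Omega\sum_u\bar\psi(u)\gamma(\{u/\ell\})=-g(\bar\psi)L(f,\psi,1), \]
where the Gauss sums satisfy $g(\psi)g(\bar\psi)=\ell$. The trivial components both vanish, since $\sum_u\gamma(\{u/\ell\})=(a_\ell-2)\gamma(\{0\})=0$.

Apply Shapiro's lemma to $z_L$, and map the group ring to $(\Z/p^n)[\eta]/(\eta^2)$ by $\sigma\mapsto1+\eta\lambda(\sigma)$. This gives a cocycle $x\pm\eta w$, where $x$ and $w$ take values in $T/p^n$ and $dw=-\lambda\cup x$. By Theorem~\ref{kato1}(1), we may take for $x$ the product of $k(2-a_\ell)$ and a fixed cocycle representing $z$. Scale $s$ in the same way. Then
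\[ c=\lambda\cup s+w\cup y \]
is a $2$-cocycle of $G_{S\cup\{\ell\}}$ with values in $\mu_{p^n}$, so its local invariants sum to zero.

At $\ell$ we have $y=d\upsilon_n$, so $c$ is cohomologous to $\lambda\cup(s-x\cup\upsilon_n)$. The second factor is an unramified cocycle. By the definition of $\lambda$, the invariant is $\pm$ its value at $\tau_n$. This tends to $\pm k\Tr((2-a_\tau)h_\tau(z,y))$.

At the places in $S\cup\{\infty\}$, the character $\lambda$ is trivial and the invariant is the Tate pairing of $w$ with $y$. It vanishes away from $p$. At $p$, which splits in $L$, it equals $\pm\sum_\sigma\lambda(\sigma)(\sigma\exp^*z_L)(\log y)$, computed at one place of $L$. Insert \eqref{expL} and substitute $\sigma\mapsto\sigma\sigma_u^{-1}$. Since $\sum_u\gamma(\{u/\ell\})=0$ and $\Tr_{L/\Q}\xi=-1$, the result is $\pm k\Tr(E\gamma(\Theta_n)\log_\omega y)$, up to an error tending to zero.
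\end{proof}

\subsection{Intersecting modular symbols}
In this subsection and the next, $f$ has root number $-1$. By \cite{FH} there is a field $K$ of discriminant $-D<0$ in which the primes dividing $2N$ split, and whose character $\eps=(\frac\cdot D)$ satisfies $L(f,\eps,1)\ne0$. For large $n$ we have $\ell\equiv1\bmod D$. Put $C_\eps=\sum_{v\bmod D}\eps(v)\{v/D\}$.

Call $k\ge1$ \emph{inert} if it is prime to $N$ and $\eps(k)=-1$. Let $\cM_k$ be the set of integral matrices $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with
\[ \det g=kD,\qquad N\mid c,\qquad a,c,d>0>b . \]
For such $g$, write $D=D'D''$ with $D''=\gcd(b,D)$, and put $\eps(g)=(\frac{ab}{D'})(\frac{cd}{D''})$. The matrix $g$ has rank one modulo each prime dividing $D$. Hence $\eps(g)=\eps(v)$ if $(b,d)\equiv v(a,c)\bmod D$ for a unit $v$, which is then unique, and $\eps(g)=0$ if there is no such $v$. Extend $\lambda$ to $\Q_\ell^\times$ by $\lambda(\ell)=0$, and set
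\[ \Phi(T_k)=\sum_{g\in\cM_k}\eps(g)\,\lambda(Nb/c)\in\Z/p^n . \]
We extend $\Phi$ linearly to combinations of the correspondences $T_k$ with $k$ inert.

\begin{lemma}\label{proj}
Let $a\in F$. A nonzero integer multiple of the endomorphism of $H_1(X(\CC),\mathrm{cusps};\Q)$ that is $a$ on the $f$-part and zero on its Hecke complement has the form $t=t_0T_m$. Here $m$ is inert, and $t_0$ is an integral combination of operators $T_k$ with $(k,N)=1$ and $\eps(k)=1$ that vanishes on the complement.
\end{lemma}
\begin{proof}
These $T_k$ span a semisimple algebra. It contains $T_q$ for split primes $q\nmid N$, and $T_qT_{q'}$ for inert primes $q,q'$. A system of eigenvalues that agrees with $f^\sigma$ on this algebra belongs to $f^\sigma$ or to $f^\sigma\otimes\eps$, and the latter does not occur at level $N$. So the algebra has the $f$-part, a copy of $F$, as a direct factor. Since $f\ne f\otimes\eps$, we can take $m$ with $a_m\ne0$.
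\end{proof}

\begin{proposition}\label{count}
For $t$ as in Lemma~\ref{proj}, the ordinary intersection number satisfies
\[ \Theta_n\cdot t(T_\ell-2)C_\eps=\pm2\,\Phi\bigl(t(T_\ell-2)^2\bigr). \]
\end{proposition}
\begin{proof}
Let $\chi=1+\eta\lambda$, with values in $(\Z/p^n)[\eta]/(\eta^2)$. The chains
\[ C_1=\sum_{u\in(\Z/\ell)^\times}\chi(u)\{u/\ell\},\qquad C_2=\sum_{v\in(\Z/\ell D)^\times}\chi(v)\eps(v)\{v/\ell D\} \]
are cycles, because their coefficients sum to zero. We have $C_1=(T_\ell-2)\{0\}+\eta\Theta_n$ and $C_2\equiv(T_\ell-2)C_\eps\bmod\eta$. Also $t\{0\}=0$. So the left hand side is the coefficient of $\eta$ in $C_1\cdot tC_2$. It suffices to show, for inert $m$ prime to $\ell$, that the coefficient of $\eta$ in $C_1\cdot T_mC_2$ is
\begin{equation}\label{goal}
 \pm2\,\Phi\bigl(T_m(T_\ell-2)^2\bigr)=\pm2\,\Phi\bigl(T_{m\ell^2}-4T_{m\ell}+(\ell+4)T_m\bigr).
\end{equation}

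\emph{The cusps.} Near $\infty$, the two cycles consist of vertical rays at positions $x_i$ and $y_j$. These are distinct modulo $\Z$, because only the $y_j$ have $D$ in the denominator. If $\alpha_i$ and $\beta_j$ are the coefficients, the local intersection number is $\pm\sum\alpha_i\beta_j\lfloor x_i-y_j\rfloor$. It depends only on the positions modulo $\Z$, since $\sum\alpha_i=\sum\beta_j=0$. By Hermite's identity it equals
\[ \pm\sum_{ad=m}\ \sum_{u,v}\chi(u)\chi(v)\eps(v)\Bigl\lfloor\frac{du}\ell-\frac{av}{\ell D}\Bigr\rfloor . \]
The inner sum is $\eps(a)$ times a quantity independent of $a$, and $\sum_{a\mid m}\eps(a)=0$. So $\infty$ contributes nothing. For $M$ prime to $N$ we have, on $X$,
\begin{equation}\label{fricke}
 w_N\{u/M\}=-\{u'/M\},\qquad Nuu'\equiv-1\bmod M .
\end{equation}
Thus the same argument, with $\chi^{-1}$ in place of $\chi$, applies at the cusp $0$. No other cusp occurs.

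\emph{The interior.} We count the crossings of $\{u/\ell\}$ with $\delta\{v/\ell D\}$ in the upper half plane. Here $\delta$ runs through the integral matrices of determinant $m$ that are upper triangular modulo $N$, taken up to sign. Put
\[ g=\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}\ell&-u\\0&1\end{pmatrix}\delta\begin{pmatrix}1&v\\0&\ell D\end{pmatrix}. \]
There is a crossing exactly when $bc<0<ad$. Normalize so that $a,d>0$. The sign of the crossing is then given by the sign of $c$. Negating $b,c,u,v$ changes both this sign and the sign of the coefficient. So we may restrict to $g\in\cM_{m\ell^2}$ and multiply by $2$.

For given $g$, the matrix $\delta$ is integral exactly when $(b,d)\equiv v(a,c)\bmod D$ and
\begin{equation}\label{U}
 a+uc\equiv d-vc\equiv0\bmod\ell,\qquad b+ud\equiv v(a+uc)\bmod\ell^2 .
\end{equation}
Let $U(g)\subseteq(\F_\ell^\times)^2$ be the set of solutions of \eqref{U}. The coefficient we want is
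\[ \pm2\sum_{g\in\cM_{m\ell^2}}\eps(g)\sum_{(u,v)\in U(g)}\lambda(uv). \]

Divide $\cM_{m\ell^2}$ into classes by fixing $ad$, $bc$ and the $\ell$-adic valuations of the four entries. Two matrices in one class differ by $(a,b,c,d)\mapsto(ra,r'b,c/r',d/r)$ with $\ell$-adic units $r,r'$. This changes $U(g)$ by $(u,v)\mapsto(rr'u,r'v/r)$. So the inner sum differs from $\#U(g)\,\lambda(Nb/c)$ by a constant of the class.

These constants do not contribute. Indeed, apply $(a,b,c,d)\mapsto(d,-c/N,-Nb,a)$ to the prime-to-$\ell$ parts of the entries. This is an involution of the class, and it multiplies $\eps(g)$ by $\eps(-N)=-1$. We are left with
\[ \pm2\sum_{g\in\cM_{m\ell^2}}\#U(g)\,\eps(g)\,\lambda(Nb/c). \]

\emph{The count at $\ell$.} Now fix the prime-to-$\ell$ parts of the entries, which determine $\eps(g)\lambda(Nb/c)$. Also fix $i=v_\ell(ad)$ and $j=v_\ell(bc)$. Either $i=j\le1$ or $\min(i,j)=2$. The corresponding matrices in $\cM_{m\ell}$ and $\cM_m$ have $i,j$ lowered by $1$ and by $2$. Their total weight in the argument of $\Phi$ in \eqref{goal} is $1$ if $i=j=0$, is $4-4=0$ if $i=j=1$, and otherwise is
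\[ (i+1)(j+1)-4ij+(\ell+4)(i-1)(j-1)=(\ell-1)(i-1)(j-1)-2 . \]
We compare this with $\sum\#U(g)$. If $\ell\nmid c$, then \eqref{U} has one solution when $i=0$ and none otherwise. This follows from
\[ c\bigl(b+ud-v(a+uc)\bigr)=(a+uc)(d-vc)-\det g . \]
If $\ell\mid c$, a solution forces $g=\ell g_1$ with $g_1$ invertible modulo $\ell$. In that case $\#U(g)$ is $\ell-1$ minus the number of columns of $g_1$ consisting of two units. There are $(i-1)(j-1)$ such matrices, and each of the two columns consists of units for exactly one of them. So the two counts agree.
\end{proof}

\subsection{Comparing $\Theta_n$ with the Heegner point}
Let $H$ be the Hilbert class field of $K$, and let $\mathbf x$ be the sum of the conjugates over $K$ of a Heegner point in $X(H)$. Put $Y_\infty=\mathbf x-h_K(\infty)$ and $Y_0=\mathbf x-h_K(0)$. Their classes have the same $f$-part $P_K$. It lies in $B(\Q)\otimes\Q$, because the root number is $-1$.

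For a finite place $v$ of $K$, let $i_v$ be N\'eron's local intersection symbol on divisors of degree zero, normalized by $i_v(\dv g,Y)=\operatorname{ord}_vg(Y)$. It is integral for $v\nmid N$, and the $T_k$ with $(k,N)=1$ are self-adjoint for it.

\begin{theorem}[Gross--Zagier]\label{gzloc}
For inert $k$, the divisors $Y_\infty$ and $T_kY_0$ are disjoint. Their symbol vanishes at the places above primes that split in $K$. For every prime $q$,
\[ \sum_{v\mid q}[\F_v:\F_q]\,i_v(Y_\infty,T_kY_0)=\sum_{g\in\cM_k}\eps(g)\,v_q(Nb/c). \]
\end{theorem}
\begin{proof}
There is no ideal of norm $k$. For an ideal class $\mathcal A$, the contribution of $q$ is then computed in \cite[III.9, IV.4.6, V.1]{GZ} as the coefficient of $\log q$ in
\[ \sum_{0<\nu<kD/N}r_{\mathcal A}(kD-\nu N)\sum_{e\mid\nu}\Bigl(\frac e{D'}\Bigr)\Bigl(\frac{-N\nu/e}{D''}\Bigr)\chi_{D',D''}(\mathcal A)\log\frac\nu{e^2}, \]
where $D''=\gcd(e,D)$ and $\chi_{D',D''}$ is the genus character. Sum over $\mathcal A$, using
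\[ \sum_{\mathcal A}\chi_{D',D''}(\mathcal A)\,r_{\mathcal A}(j)=\sum_{ad=j}\Bigl(\frac a{D'}\Bigr)\Bigl(\frac d{D''}\Bigr), \]
and put $b=-e$ and $c=N\nu/e$.
\end{proof}

\begin{proposition}\label{geom}
If $t=t_0T_m$ is as in Lemma~\ref{proj} and acts on the $f$-part by $a$, then
\[ \Phi\bigl(t(T_\ell-2)^2\bigr)\longrightarrow\pm2\Tr\bigl(a(a_\tau-2)^2h_\tau(P_K,P_K)\bigr). \]
\end{proposition}
\begin{proof}
Put $M=\#B(\F_\ell)$. It tends to $M_\tau=\Nm(2-a_\tau)\ne0$. We define a pairing and evaluate it in two ways.

\emph{The pairing.} Let $Y_1,Y_2$ be disjoint divisors of degree zero over $K$, with the class of $Y_1$ in $B(K)$. Let $v\mid\ell$, so $K_v=\Q_\ell$. The class of $MY_1$ lies in the kernel of reduction of $B(K_v)$, which is uniquely $p$-divisible. Write $MY_1=p^nY'+\dv g_v$ with the class of $Y'$ in this kernel and $Y'$ in general position. Then $g_v(Y_2)$ is well defined modulo $p^n$th powers. Set
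\[ [Y_1,Y_2]=M\sum_{v\nmid N\ell}i_v(Y_1,Y_2)\,\lambda(\#\F_v)-\sum_{v\mid\ell}\lambda(g_v(Y_2))\in\Z/p^n . \]
For $\alpha\in K^\times$, both $\sum_{v\nmid N\ell}\operatorname{ord}_v(\alpha)\lambda(\#\F_v)$ and $\sum_{v\mid\ell}\lambda(\alpha_v)$ equal $\lambda(\Nm\alpha)$. Together with Weil reciprocity, this shows that the pairing vanishes when either divisor is principal. So it is a biadditive pairing on $B(K)\times J_0(N)(K)$.

\emph{Fixed divisors.} Let $Y_1,Y_2$ be independent of $n$, and let $P,Q$ be the $f$-parts of their classes. The first sum vanishes for large $n$. The divisor $Y_2$ defines an extension $\mathcal G$ of $B$ by $\mathbf G_m$, in which the class of $\dv g$ is $g(Y_2)\in\mathbf G_m$. By the Barsotti--Weil formula, $V_p\mathcal G$ is the extension $\mathcal E_{\pm Q}$ formed with the ordinary Weil pairing. The divisor $Y_1$ gives a point $\tilde P\in\mathcal G(K)$ above $P$.

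At the place $v$ belonging to $\tau_n$, we have $M\tilde P\equiv g_v(Y_2)$ modulo $p^n\mathcal G(K_v)$. The Kummer cocycle of $\tilde P$ is unramified at $v$. So $M$ times its value at $\tau_n$ is congruent to $\lambda(g_v(Y_2))$ modulo $(\tau_n-1)\mathcal G[p^n]$. Since $\tau-1$ is invertible on $V$, it follows that $\lambda(g_v(Y_2))\to\pm M_\tau\Tr h_\tau(Q,P)$. The other place above $\ell$ gives the same expression for the complex conjugate points. Hence
\begin{equation}\label{limit}
 [Y_1,Y_2]\mp M_\tau\Tr\bigl(h_\tau(Q,P)+h_\tau(\bar Q,\bar P)\bigr)\longrightarrow0 .
\end{equation}
As $J_0(N)(K)$ is finitely generated, this stays true when $Y_2$ varies with $n$.

\emph{Heegner divisors.} Take $Y_1=t_0Y_\infty$ and $Y_2=T_m(T_\ell-2)^2Y_0$. By Theorem~\ref{gzloc}, the first sum in $[Y_1,Y_2]$ is $\Phi(t(T_\ell-2)^2)$. In view of \eqref{limit}, it remains to show that the terms at $\ell$ vanish.

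Let $H_\ell$ be the ring class field of conductor $\ell$. The norm relation for Heegner points says that $(T_\ell-2)Y_0=\Tr_{H_\ell/K}(x_\ell-(0))$, where $x_\ell$ has conductor $\ell$. So $g_v(Y_2)$ is a norm from $H_\ell\otimes_KK_v$. Since $\ell$ splits completely in $H$, the completions of $H_\ell$ are totally ramified of degree $\ell-1$ over $\Q_\ell$. Their norm group is generated by one uniformizer and $1+\ell\Z_\ell$. On the other hand,
\[ \operatorname{ord}_vg_v(Y_2)=M\,i_v(Y_1,Y_2)-p^n\,i_v(Y',Y_2)\equiv0\bmod p^n, \]
because $i_v(Y_1,Y_2)=0$. Thus $g_v(Y_2)$ is a $p^n$th power.
\end{proof}

\begin{theorem}[Tame Gross--Zagier formula]\label{tame}
There is $\rho\in F^\times$, independent of $\tau$, such that
\[ \frac{L'(f,1)}\Omega=\rho\,\hh(P_K,P_K)\qquad\text{and}\qquad\gamma(\Theta_n)\longrightarrow\pm\rho\,(a_\tau-2)\,h_\tau(P_K,P_K). \]
\end{theorem}
\begin{proof}
Combine Propositions~\ref{count} and~\ref{geom}, and let $a$ run through a basis of $F$. On $f$-parts, we obtain
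\[ \Theta_n\cdot C_\eps\longrightarrow\pm4(a_\tau-2)\,h_\tau(P_K,P_K). \]
Let $\Theta_\infty$ be the real class in the plus part of the $f$-part with $\Omega\gamma(\Theta_\infty)=L'(f,1)$. The period of $2\pi if^\sigma dz$ over $C_\eps$ is $-i\sqrt D\,L(f^\sigma,\eps,1)$. By Riemann's bilinear relation, the $\sigma$-component of $\Theta_\infty\cdot C_\eps$ is
\[ \pm\frac{2\sqrt D\,L'(f^\sigma,1)\,L(f^\sigma,\eps,1)}{8\pi^2\|f^\sigma\|^2}. \]
The formula of Gross and Zagier \cite[Theorem I.6.3]{GZ}, written for the height over $\Q$ as in \cite[\S3]{KS}, thus says that $\Theta_\infty\cdot C_\eps=\pm4\hh(P_K,P_K)$. Finally, $\gamma$ and the intersection with the $f$-part of $C_\eps$ differ by a factor in $F^\times$.
\end{proof}

\subsection{The formula for Kato's class}

\begin{theorem}\label{pr}
Assume that $L(f,1)=0$.
\begin{enumerate}
\item If $\Lrk A\ge2$, then $z=0$.
\item If $\Lrk A=1$, let $P\in A(\Q)$ and $Q\in B(\Q)$ have infinite order. Then the fraction below lies in $F^\times$, and
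\[ z=\pm E\,\frac{L'(f,1)}{\Omega\,\hh(P,Q)}\,\log_\omega(Q)\,P . \]
\end{enumerate}
\end{theorem}
\begin{proof}
(1) If the root number is $-1$, then $P_K=0$, and $\gamma(\Theta_n)\to0$ by Theorem~\ref{tame}. If it is $+1$, then $w_N$ acts by $-1$ on the $f$-part, whereas $w_N\Theta_n=\Theta_n$ by \eqref{fricke}. So again $\gamma(\Theta_n)\to0$. Proposition~\ref{rubin} gives $h_\tau(z,z)=0$ for all regular $\tau$, and Lemma~\ref{nonzero} gives $z=0$.

(2) The right hand side does not depend on $P$, $Q$ or $\omega$, so take $P=Q=P_K$. Since $\Sha(A)$ is finite, $z=\beta P$ with $\beta\in F_p$. Proposition~\ref{rubin} and Theorem~\ref{tame} give
\[ \beta\,h_\tau(P,P)=\pm E\rho\log_\omega(P)\,h_\tau(P,P). \]
For each $\p$, choose $\tau$ by Lemma~\ref{nonzero} and cancel.
\end{proof}

\section{Comparing $\#\Sha$ with its analytic order}\label{s:descent}

We now evaluate the defect at the trivial character, using global duality.

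\subsection{The formula for $\delta_p$}

\begin{theorem}\label{descent}
Let $A$ be a modular abelian variety with $\Lrk A\le1$. For every prime $p$,
\[ \delta_p(A)=\sum_{\p\mid p}v_p(\Nm u_\p(0)). \]
\end{theorem}
\begin{proof}
Write $\sim$ for equality up to a $p$-adic unit, and let $\mathcal Y=\Hom(B(\Q_p),\Z_p)$. Since $\Sha(A)$ is finite, Poitou--Tate duality gives an exact sequence
\begin{multline*}
0\to A(\Q)\otimes\Z_p\to H^1(G_S,T)\to\mathcal Y\to\Sel_{p^\infty}(B)^\vee\to H^2(G_S,T)\\
\to\bigoplus_{v\in S\cup\{\infty\}}H^2(\Q_v,T)\to B(\Q)[p^\infty]^\vee\to0 .
\end{multline*}
Choose $\omega$ to be a basis at $p$ of the $\cO$-module of N\'eron differentials of $B$. For the N\'eron measure, $B(\Q_q)$ has volume $m_q=c_q(B)L_q(B,1)^{-1}$. By local duality, $\#H^2(\Q_q,T)=\#B(\Q_q)[p^\infty]$. This is $\sim m_q$ for $q\ne p$, while
\[ [\mathcal Y:\cO_p\cdot(\omega\circ\log)]\sim\#B(\Q_p)[p^\infty]/m_p . \]
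Also $\#H^2(\R,T)\sim\#\pi_0(B(\R))$, and $\Omega_B\sim\#\pi_0(B(\R))\cdot\Nm\Omega$.

Let $\Lrk A=0$. Then $\Sel_{p^\infty}(B)=\Sha(B)[p^\infty]$, so $H^2(G_S,T)$ is finite. By \eqref{rank0}, the image of $z$ in $\mathcal Y$ is $EL(f,1)\Omega^{-1}\cdot(\omega\circ\log)$. Counting orders in the exact sequence gives
\begin{equation}\label{euler}
 \frac{[H^1(G_S,T):\cO_pz]}{\#H^2(G_S,T)}\sim\frac{\#A(\Q)_\tors\,\#B(\Q)_\tors}{\#\Sha(B)}\cdot\frac{\Nm E}{\prod_{q\in S}m_q}\cdot\frac{L^*(B,1)}{\Omega_B\Reg_B}.
\end{equation}

Let $\Lrk A=1$. Choose $P$ and $Q$ to be $\cO$-bases at $p$ of $A(\Q)$ and $B(\Q)$ modulo torsion. We have $\log_\omega(Q)\in F_p^\times$. Otherwise $\log Q$ would lie in a hyperplane of the Lie algebra defined over $\overline\Q$. As $B$ is absolutely simple, the $p$-adic analytic subgroup theorem excludes this; see \cite[Theorem 1.1]{BSW}.

Hence $\mathcal Y$ injects into $\Hom(B(\Q),\Z_p)$, which is the quotient of $\Sel_{p^\infty}(B)^\vee$ by $\Sha(B)[p^\infty]^\vee$. It follows that $H^1(G_S,T)=A(\Q)\otimes\Z_p$ and that $H^2(G_S,T)$ is finite. If $D_F$ is the discriminant of $F$, then
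\[ [\Hom(B(\Q),\Z_p):\cO_p\cdot(\omega\circ\log)]\sim D_F\Nm\log_\omega(Q),\qquad\Reg_B\sim D_F\Nm\hh(P,Q). \]
Theorem~\ref{pr}(2) gives the index of $z$. The factors $\Nm\log_\omega(Q)$ cancel, and we obtain \eqref{euler} again.

In both cases $\Nm E/\prod m_q=1/\Tam(B)$. So the right hand side of \eqref{euler} has valuation $\delta_p(B)=\delta_p(A)$. Now apply Lemma~\ref{det}(2).
\end{proof}

\section{The defect in a family of quadratic twists}\label{s:twists}

All quadratic twists of $A$ have the same $2$-torsion. We show that their defects at $2$ are congruent, in the spirit of Greenberg--Vatsal \cite{GV}; for elliptic curves, Kato's classes are varied over quadratic twists in \cite{OAI,BT}. We then turn to the odd primes.

\subsection{The prime $2$}

\begin{theorem}\label{two}
Let $A$ be adapted, of odd level, and satisfy {\upshape(M)}. Let $\p\mid2$. Then $u_\p(A^d)\in\Lambda_\p$ for all squarefree $d$. If $dd'>0$, then $u_\p(A^d)$ is a unit if and only if $u_\p(A^{d'})$ is.
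\end{theorem}
\begin{proof}
Take $d'\ne d$ of the same sign. Let $S$ consist of the primes dividing $2Ndd'$. Put $m=8dd'$ and $G=\Gal(\Q(\sqrt{dd'})/\Q)$. Let $\pi$ be a uniformizer of $\cO_\p$, and let $\chi_d$ be the character of $\Q(\sqrt d)$. Consider
\[ M=T_\p\otimes\chi_d\otimes\Lambda_\p[G],\qquad R=(\Lambda_\p)_{(\pi)}[G]. \]
The two characters of $G$ specialize $M$ to $T_\p A^d\otimes\Lambda_\p$ and $T_\p A^{d'}\otimes\Lambda_\p$. The ring $R$ is local, with residue field $\operatorname{Frac}(\Lambda_\p/\pi)$.

We first show that $H^2_+(M)\otimes R=0$. For $k$ as in (M), the groups $H^2(\cO_{k(\mu_{2^n})}[1/S],\mu_2)$ have bounded order, since the $2$-ranks of the class groups and the numbers of places above $S$ are bounded. Over totally imaginary fields, $H^2$ is right exact. So the Iwasawa $H^2$ of $A[\p]$ over $\Q(\mu_{2^\infty})$ is finite. It equals the corresponding $H^2_+$, which surjects onto $H^2_+(A[\p]\otimes\Lambda_\p/\pi)$. The claim follows from Nakayama's lemma. Thus $\varphi$ is onto over $R$, and $\Det$ takes values in $R$.

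Under the identifications $B^d(\CC)=B(\CC)=B^{d'}(\CC)$, the plus parts of the homology of $B^d$ and of $B^{d'}$ are both $H_1(B(\CC),\Z)^{\operatorname{sgn}d}$. This sublattice is saturated. So a single $\gamma\in H^1(B(\CC),\Z)$ serves to define both defects.

Take $\kappa\equiv1\bmod Nm$. By Shapiro's lemma, the classes $z_{m2^n,S}$ of Theorem~\ref{kato1} form a class with coefficients in $T_\p\otimes\cO_\p[[\Gal(\Q(\mu_{m2^\infty})/\Q)]]$. Let $Z\in H^1(G_S,M)$ be its image. By Theorem~\ref{kato1}(2) and the uniqueness in Theorem~\ref{kato2}, the two specializations of $Z$ are $(\kappa^2-\kappa\sigma_\kappa)^2$ times the classes $\bz$ of $A^d$ and of $A^{d'}$. This factor is a unit in $R$.

Complex conjugation acts freely on $\Gal(\Q(\mu_{m2^\infty})/\Q)$, so $Z$ is trivial at the real place. Hence it lifts to $\tilde Z\in H^1_+(M)$. Since $\Q(\sqrt{dd'})$ is real, a basis $e$ of $(T_\p\otimes\chi_d)^+$ lies in $M^+$. By Lemma~\ref{det}(1), the element
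\[ (\kappa^2-\kappa\sigma_\kappa)^{-2}\Det(e,\tilde Z)\in R \]
specializes to representatives $u$ and $u'$ of the two defects. So these lie in $(\Lambda_\p)_{(\pi)}$ and are congruent modulo $\pi$. By Theorem~\ref{kato2} they also lie in $\Lambda_\p[1/2]$. Therefore $u,u'\in\Lambda_\p$ and $u\equiv u'\bmod\pi\Lambda_\p$.
\end{proof}

\subsection{Odd primes}

\begin{theorem}\label{imc}
Let $A$ be a modular abelian variety with newform $f$ of level $N$, and let $\p\mid p>2$. Suppose that $A[\p]$ is irreducible, and ramified at a prime $q\ne p$ with $v_q(N)=1$. Then $u_\p(A)$ is a unit in each of the following cases.
\begin{enumerate}
\item $v_p(N)\le1$ and $a_p\notin\p$.
\item $a_q=-1$, and the semisimplification of $A[\p]|_{G_{\Q_p}}$ is not of the form $\psi\oplus\psi$ or $\psi\oplus\psi(1)$.
\item $p\ge5$, and $f$ is the twist of a $\p$-ordinary newform of squarefree level by a quadratic character whose conductor is divisible by $p$ and prime to that level.
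\end{enumerate}
\end{theorem}
\begin{proof}
All stable lattices in $V_\p$ are homothetic, so the claim is the central branch of \cite[Conjecture 12.10]{Ka}. Case (1) is \cite[Theorem 1]{SU} and \cite[Theorem A]{Sk}. These are stated with $p$-adic $L$-functions; for the translation see \cite[\S17.13]{Ka}, and \cite{Wu} when $p\mid N$. Case (2) is \cite[Theorems 1.1 and 1.7]{FW}. Case (3) is \cite[Theorem 9.21(c)]{BSTW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
We may assume that $A$ is adapted. By Theorems~\ref{descent} and~\ref{two}, $\delta_2(A^d)\ge0$, with equality exactly when all $u_\p(A^d)$ with $\p\mid2$ are units. This condition depends only on the sign of $d$, which proves (1).

For (2), let $\p\mid p>2$. By Theorem~\ref{descent} and (R), it suffices to place $A^d$ in one of the cases of Theorem~\ref{imc}.
\begin{itemize}
\item If $p\nmid d$ and $a_p\notin\p$, use case (1). This covers the primes $p\mid N$.
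\item If $p\nmid N$ and $a_p^2\not\equiv1\bmod\p$, use case (2). Here $A^d[\p]|_{G_{\Q_p}}$ is irreducible when $a_p\in\p$. Otherwise, the ratio of its two characters is the cyclotomic character times a nontrivial unramified character.
\item In the remaining case $p\mid d$ and $a_p\equiv\pm1\bmod\p$. Then $p\ge5$ by assumption, and case (3) applies.\qedhere
\end{itemize}
\end{proof}

\section{The example of level $35$}\label{s:example}

We check the hypotheses of Theorem~\ref{general} for $J$, verify the $2$-part of strong BSD for one twist of each sign, and show that almost all twists have $L$-rank at most $1$. The computations can all be done by hand.

\subsection{Residual representations and reduction}
The curve $X_0(35)$ has the equation $y^2=(x^2+x-1)(x^6-5x^5-9x^3-5x-1)$, and $t=x-1/x$ gives the map of degree $2$ to \eqref{curve}. We take the following from the example of level $35$ in \cite[\S2]{KS}. With $\beta=(1+\sqrt{17})/2$, we have $\Z[f]=\cO=\Z[\beta]$, $a_2=-\beta$ and $a_3=\beta-1$, and $J[\p]$ is irreducible for all $\p\nmid2$. As $J$ is semistable, all its endomorphisms are defined over $\Q$. Since $a_3$ generates $\cO/3=\F_9$, the element $a_3^2-1$ is prime to $3$.

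Modulo $5$, the sextic in \eqref{curve} is $(t+1)^2(t-1)^2(t-2)^2$. The special fibre has two rational components meeting in three rational nodes, of thicknesses $2,2,3$. So $a_5=1$ and $c_5=2\cdot2+2\cdot3+2\cdot3=16$. Modulo $7$, the sextic is $(t+1)^2(t-3)^2(t^2+4)$. The fibre is irreducible with nodes of thicknesses $2$ and $1$, so the component group has order $2$. We have $a_7=-1$, because $w_7$ acts trivially on $J$.

\begin{lemma}\label{hyp}
The surface $J$ satisfies {\upshape(M)} and {\upshape(R)}. We have $2\cO=\p'\p''$, where the image of $G_\Q$ on $J[\p'']$ is $\mathrm{GL}_2(\F_2)$.
\end{lemma}
\begin{proof}
If (R) failed, level lowering \cite{Ri90} would give a cusp form of weight $2$ and level $5$ or $7$. There is none.

The cubic in \eqref{curve} has the root $\alpha^2+2\alpha+3$ in $k=\Q(\alpha)$, where $\alpha^3+2\alpha-2=0$. The description of $J[2]$ by Weierstrass points shows that it has two trivial composition factors. Its third factor is the two-dimensional summand of the permutation module of $k$. As $k$ has discriminant $-140$, this gives the last statement.

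The Minkowski bound of $k$ is less than $4$, we have $2\cO_k=(\alpha)^3$, and $3$ is inert. Since $k$ has one real place, its narrow class number is $1$. Let $L$ be the $2$-Hilbert class field of $k(\mu_{2^n})$. Then $\Gal(L/k)$ is a $2$-group. An inertia group above $(\alpha)$ must be the whole group, for otherwise $k$ would have a quadratic extension unramified at all finite places. So $k(\mu_{2^n})$ has odd class number. This proves (M).
\end{proof}

\subsection{The $2$-part for $d=\pm1$}
For $d=1$ the next result is contained in \cite{KS}. Working over $K=\Q(i)$ gives both signs at once.

\begin{proposition}\label{base}
The surfaces $J$ and $J^{-1}$ have $L$-rank $0$, and $\delta_2(J)=\delta_2(J^{-1})=0$.
\end{proposition}
\begin{proof}
In characteristic $7$ the only supersingular $j$-invariant is $1728$. So $X_0(5)$ has four supersingular points there, with weights $w=\#\mathrm{Aut}/2$ equal to $2,2,1,1$. Frobenius preserves the weights, and it acts by $a_7=-1$ on the two-dimensional $f$-part of the space of functions on these points. This part therefore consists of the functions $\phi=(x,-x,y,-y)$, and $\sum\phi^2/w=x^2+2y^2$.

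The operator $T_2$ is integral and self-adjoint. So it acts on $(x,y)$ by an integral matrix $\left(\begin{smallmatrix}a&2c\\c&e\end{smallmatrix}\right)$ with $(a-e)^2+8c^2=17$. This forces $c=\pm1$ and $a-e=\pm3$. An eigenvector with $y=1$ then satisfies $x^2\pm3x-2=0$, whence $x^2+2=\pm x\sqrt{17}$.

The points with complex multiplication by $\Z[i]$ have weight $2$. Gross's formula \cite[Theorem 1.2]{CST} gives
\[ \frac{2\,L(f^\sigma/K,1)}{8\pi^2\|f^\sigma\|^2}=\frac14\Bigl(\frac{x^2}{x^2+2}\Bigr)^\sigma,\qquad\text{where}\quad\Nm\frac{x^2}{x^2+2}=\frac2{17}. \]
In particular, $L(J/K,1)\ne0$. Since \eqref{curve} is a quotient of $X_0(35)$ of degree $2$, the period comparison in \cite[\S4.4]{KS} reads
\[ \prod_\sigma8\pi^2\|f^\sigma\|^2=\frac{2^2\cdot17}{c_0^2}\,\Omega_{J/K} \]
with a positive integer $c_0$. Thus $4L(J/K,1)/\Omega_{J/K}=1/(2c_0^2)$.

The prime $5$ splits in $K$ and $7$ is inert, so $\Tam(J/K)=16^2\cdot2=2^9$. By Lemma~\ref{hyp}, $J(K)[\p'']=0$. The group $J(K)[\p'^\infty]$ injects into the $\F_{49}$-points of the N\'eron model. The torus splits over $\F_{49}$ and contributes $16$ to the $\p'$-part, and the component group contributes at most $2$. So $v_2(\#J(K)_\tors)\le5$. Hence
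\[ \#\Sha(J/K)_\an=\frac{4L(J/K,1)}{\Omega_{J/K}}\cdot\frac{(\#J(K)_\tors)^2}{\Tam(J/K)} \]
has $2$-adic valuation at most $-1+10-9=0$.

The quotient $\#\Sha_\an/\#\Sha$ is invariant under Weil restriction \cite{Mi72}, and the Weil restriction of $J/K$ is isogenous to $J\times J^{-1}$. So $\delta_2(J)+\delta_2(J^{-1})\le0$. Both terms are nonnegative by Theorem~\ref{general}(1).
\end{proof}

\subsection{The $L$-rank of almost all twists}
Put $W=V_{\p''}J$, a two-dimensional $\Q_2$-vector space. For each $d$ we have $H^1(\Q_v,W^d)=0$ for $v\ne2$. The space $H^1(\Q_2,W^d)$ is a plane with a nondegenerate symmetric Tate pairing. It contains the isotropic line $H^1_f$, and hence exactly one other isotropic line. Using the first or the second line as the local condition at $2$ defines two Selmer groups $\Sel_1(W^d)$ and $\Sel_2(W^d)$.

\begin{theorem}[Smith]\label{smith}
For $i=1,2$, we have $\dim\Sel_i(W^d)\le1$ for all squarefree $d$ outside a set of density zero.
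\end{theorem}
\begin{proof}
Apply \cite[II, Theorem 2.14]{Sm} to $J[\p''^\infty]\cong(\Q_2/\Z_2)^2$, for each choice of local twists at $\infty,2,5,7$. That theorem allows any divisible local conditions that are self-dual for a perfect alternating pairing. We take the image of the chosen line at $2$, and zero at $\infty,5,7$.

The remaining hypotheses hold because the image on $J[\p'']$ is $S_3$; compare \cite[II, Example 3.3]{Sm}. Indeed, this module is irreducible, so all twists are favored and it is uncofavored. It has no nontrivial equivariant automorphism. There is no nonzero universal Selmer element, as $H^1(S_3,\F_2^2)=0$.

The theorem describes the successive $2^k$-Selmer ranks by the Markov chain of kernel dimensions of random alternating matrices. This chain reaches $0$ or $1$ with probability one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $a_5=1$ and $a_7=-1$, every $d\in\mathcal D$ satisfies the conditions of Theorem~\ref{general}(2). Part (1) follows from Lemma~\ref{hyp} and Proposition~\ref{base}, with $d_0=\pm1$.

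For (2), suppose that $H^2(G_S,W^d)\ne0$. Then $\dim H^1(G_S,W^d)\ge2$ by the Euler characteristic formula. By reciprocity, the image of this space in $H^1(\Q_2,W^d)$ is isotropic, so it lies in one of the two lines. Hence $\dim\Sel_i(W^d)\ge2$ for some $i$. By Theorem~\ref{smith}, we therefore have $H^2(G_S,W^d)=0$ for all $d$ outside a set of density zero.

Let $A$ be adapted and isogenous to $J$. By Proposition~\ref{base} and Theorems~\ref{descent} and~\ref{two}, $u_{\p''}(A^d)$ is a unit for every squarefree $d$. When $H^2(G_S,W^d)=0$, Lemma~\ref{det}(2) shows that the class $z$ of $A^d$ is nonzero. Then $\Lrk J^d\le1$ by Theorem~\ref{pr}(1).

Finally, for $d$ prime to $35$, the root number of $f\otimes\chi_d$ is $\operatorname{sgn}(d)(\frac d5)(\frac d7)$. It takes each value on half of every residue class in $\mathcal D$.
\end{proof}

\begin{thebibliography}{BSTW}
\bibitem[BDV]{BDV} M. Bertolini, H. Darmon, R. Venerucci, \emph{Heegner points and Beilinson--Kato elements: a conjecture of Perrin-Riou}, Adv. Math. 398 (2022).
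\bibitem[BKS]{BKS} D. Burns, M. Kurihara, T. Sano, \emph{On derivatives of Kato's Euler system for elliptic curves}, J. Math. Soc. Japan 76 (2024).
\bibitem[BSTW]{BSTW} A. Burungale, C. Skinner, Y. Tian, X. Wan, \emph{Zeta elements for elliptic curves and applications}, arXiv:2409.01350.
\bibitem[BSW]{BSW} A. Burungale, C. Skinner, X. Wan, \emph{A refined non-vanishing of the $p$-adic logarithm of a rational point on an abelian variety}, arXiv:2603.20886.
\bibitem[BT]{BT} A. Burungale, Y. Tian, \emph{A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem}, arXiv:2611.11566.
\bibitem[CST]{CST} L. Cai, J. Shu, Y. Tian, \emph{Explicit Gross--Zagier and Waldspurger formulae}, Algebra Number Theory 8 (2014).
\bibitem[FH]{FH} S. Friedberg, J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. 142 (1995).
\bibitem[FK]{FK} T. Fukaya, K. Kato, \emph{A formulation of conjectures on $p$-adic zeta functions in noncommutative Iwasawa theory}, Amer. Math. Soc. Transl. (2) 219 (2006).
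\bibitem[FW]{FW} O. Fouquet, X. Wan, \emph{The Iwasawa Main Conjecture for universal families of modular motives}, arXiv:2107.13726.
\bibitem[GV]{GV} R. Greenberg, V. Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent. Math. 142 (2000).
\bibitem[GZ]{GZ} B. Gross, D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).
\bibitem[Ja]{Ja} H. Jacquet, \emph{Sur un r\'esultat de Waldspurger}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
\bibitem[Ka]{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[KL]{KL} V. Kolyvagin, D. Logach\"ev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).
\bibitem[KS]{KS} T. Keller, M. Stoll, \emph{Complete verification of strong BSD for many modular abelian surfaces over $\Q$}, Forum Math. Sigma 13 (2025).
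\bibitem[Mi72]{Mi72} J. S. Milne, \emph{On the arithmetic of abelian varieties}, Invent. Math. 17 (1972).
\bibitem[Mi06]{Mi} J. S. Milne, \emph{Arithmetic duality theorems}, 2nd ed., 2006.
\bibitem[MT]{MT} B. Mazur, J. Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. 54 (1987).
\bibitem[OAI]{OAI} OpenAI, \emph{The two-primary Birch--Swinnerton-Dyer formula in Selmer corank at most one} and \emph{Exact Birch--Swinnerton-Dyer formula from low Selmer corank}, preprints, 2026, github.com/openai/math.
\bibitem[PR87]{PR87} B. Perrin-Riou, \emph{Points de Heegner et d\'eriv\'ees de fonctions $L$ $p$-adiques}, Invent. Math. 89 (1987).
\bibitem[PR93]{PR93} B. Perrin-Riou, \emph{Fonctions $L$ $p$-adiques d'une courbe elliptique et points rationnels}, Ann. Inst. Fourier 43 (1993).
\bibitem[Ri76]{Ri76} K. Ribet, \emph{Galois action on division points of abelian varieties with real multiplications}, Amer. J. Math. 98 (1976).
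\bibitem[Ri90]{Ri90} K. Ribet, \emph{On modular representations of $\Gal(\overline\Q/\Q)$ arising from modular forms}, Invent. Math. 100 (1990).
\bibitem[Ru]{Ru} K. Rubin, \emph{Abelian varieties, $p$-adic heights and derivatives}, in: Algebra and number theory (Essen, 1992), de Gruyter, 1994.
\bibitem[Sk]{Sk} C. Skinner, \emph{Multiplicative reduction and the cyclotomic main conjecture for $\mathrm{GL}_2$}, Pacific J. Math. 283 (2016).
\bibitem[Sm]{Sm} A. Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II}, arXiv:2207.05674 and arXiv:2207.05143.
\bibitem[SU]{SU} C. Skinner, E. Urban, \emph{The Iwasawa main conjectures for $\mathrm{GL}_2$}, Invent. Math. 195 (2014).
\bibitem[Wu]{Wu} C. Wuthrich, \emph{On the integrality of modular symbols and Kato's Euler system for elliptic curves}, Doc. Math. 19 (2014).
\end{thebibliography}
\end{document}
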